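\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\newtheorem{tm}{Theorem}[section]
\newtheorem{proposition}[tm]{Proposition}
\newtheorem{lemma}[tm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[tm]{Remark}
\numberwithin{equation}{section}

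\title[Galois orbits and torsion of $\Q$-curves]{Galois orbits of torsion points and torsion of $\Q$-curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a uniform open image theorem, polynomial in the degree, for all non-CM elliptic curves whose Galois image is intransitive. We deduce a polynomial bound for the number of Galois orbits on the points of any given order, and we determine the maximal order of growth of the torsion of $\Q$-curves.
\end{abstract}
\maketitle

\section{Introduction}

Mazur \cite{mazur} and Merel \cite{merel} proved that the number of torsion points of an elliptic curve fixed by the Galois group of a number field is bounded in terms of the degree $d$ of the field. Two questions go beyond this. Serre \cite{serre72} asked whether, for curves without complex multiplication (CM), the whole Galois action is uniformly large. A question going back to Hindry and Silverman \cite{hs} is whether the torsion subgroup always has order $O(d\log\log d)$. The published general bounds are exponential in $d$.

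Better bounds are known for special families. Clark and Pollack \cite{cp} found the maximal order of growth for CM curves. Polynomial bounds hold for curves with rational $j$-invariant \cite{cp2} and for curves isogenous to them \cite{bg}, and in the first case Bourdon \cite{bourdon} recently reached $O(d^{1+\epsilon})$. All of these curves are \emph{$\Q$-curves}, that is, they are isogenous over $\Qbar$ to each of their Galois conjugates. Le Fourn and Najman \cite{ln} classified the torsion groups of $\Q$-curves over quadratic fields, and Cremona and Najman \cite{cn} studied fields of odd degree. In general degree one meets Elkies' conjecture \cite{elkies} that the degrees of central non-CM $\Q$-curves are bounded, which is open.

For Serre's question over $\Q$, Borel images were excluded by Mazur \cite{mazur}, and normalizers of split Cartan subgroups by Bilu and Parent \cite{bp}. Proper subgroups of normalizers of non-split Cartan subgroups were excluded in \cite{ll,ful}, and Lemos \cite{lemos} answered the question for curves with a rational isogeny. There are related results for quadratic $\Q$-curves \cite{lf}. In each of these results over $\Q$, the Galois group fails to be transitive on the points of some given order. We show that this failure alone suffices, over every number field.

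Let $E/\Qbar$ be a non-CM elliptic curve and let $e$ be the number of isogeny classes among its Galois conjugates. Thus $e\leq[\Q(j(E)):\Q]$, and $e=1$ means that $E$ is a $\Q$-curve. Identify the rational adelic Tate module of $E$ with $\A^2$. The maps $\phi\circ\sigma$, where $\sigma\in\Gal(\Qbar/\Q)$ and $\phi:E^\sigma\to E$ is a quasi-isogeny, form a group $\Gamma\subset\GL_2(\A)$, the \emph{extended Galois image}. Let $\Gamma^1$ be its subgroup defined by $|\det|=1$, and put
\[I(E)=\vol(\GL_2(\Zh))/\vol(\Gamma^1).\]
Call $E$ \emph{transitive} if $\Gamma$ acts transitively on the set $\cV$ of nonzero rational multiples of primitive vectors of $\Zh^2$.

Suppose for example that $E$ is isogenous to none of its other conjugates. Then $I(E)$ is the index of the usual adelic image over $\Q(j(E))$, with $-1$ adjoined. In this case $E$ is transitive exactly when, for every $n$, there is a single closed point of $X_1(n)$ above $j(E)$.

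\begin{tm}\label{main}
There are absolute constants $C,\kappa$ such that every non-CM elliptic curve $E/\Qbar$ either is transitive or satisfies $I(E)\leq Ce^{\kappa}$.
\end{tm}

We draw two consequences, again with absolute constants $C,\kappa$.

\begin{tm}\label{orbits}
Let $E$ be a non-CM elliptic curve over a number field $K$ of degree $d$. For every $n$, the group $\Gal(\Qbar/K)$ has at most $Cd^\kappa$ orbits on the points of $E$ of order $n$.
\end{tm}

\begin{tm}\label{torsion}
Let $E$ be a non-CM elliptic curve over a number field $K$ of degree $d\geq3$. Then
\[\#E(K)_{tors}\leq\max\Big\{\frac{\pi^2d}{3e},\ Ce^\kappa\sqrt{d\log\log d}\Big\}.\]
If $T(d)$ is the largest order of the torsion group of a $\Q$-curve, with or without CM, over a field of degree $d$, and $\gamma_0$ is Euler's constant, then
\[\limsup_{d\to\infty}\frac{T(d)}{d\log\log d}=\frac{\pi\exp(\gamma_0)}{\sqrt3}.\]
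\end{tm}

So the question of Hindry and Silverman has a positive answer for $\Q$-curves, and more generally whenever $e\leq d^{1/(2\kappa)}$. Since $e\leq d$, Theorem \ref{torsion} and \cite{cp} also bound the torsion of every elliptic curve polynomially in $d$.

\begin{remark}
We do not compute $C$ and $\kappa$. We also do not bound $I(E)$ for transitive curves, such as could arise from rational points of $X_{ns}^+(p)$ or $X_0^+(p)$. Improving our bound $O(d)$ for non-CM $\Q$-curves to $o(d)$ would exclude such points for large $p$.

Turcas \cite{turcas} derives Serre uniformity from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{turcas} an announcement by Alp\"oge, with proofs omitted, that the mod $p$ image contains $\SL_2(\F_p)$ for $p\gg d^4$. We use neither statement. That bound concerns one prime at a time rather than the adelic index. It also depends on the degree of the field rather than on $e$, and this degree is not known to be bounded for central $\Q$-curves.
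\end{remark}

The proof compares two estimates for the N\'eron--Tate pairings between the conjugates of $E$ and their Hecke translates. By Kato's theorem \cite{kato} and the functional equation of Godement and Jacquet \cite{gj}, these pairings satisfy a summation formula. If the height of $E$ is large, only the pairings of a point with itself matter. The formula then says that the Haar measure of $\Gamma$, suitably weighted, is almost its own Fourier transform on $M_2(\A)$, and this forces transitivity.

Several of the ideas have antecedents. Parent \cite{parent} combined the winding quotient with Mumford's inequality \cite{mumford} to bound heights of quadratic points. Playing height bounds against isogeny estimates is the strategy of \cite{bp}. Generating series of heights of Hecke translates come from \cite{gz,yzz}, and the use of positivity in Lemma \ref{poisson} resembles the linear programming bounds of \cite{ce}.

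\section{Definitions and results from the literature}

Put $G=\GL_2(\A)$ and $U=\GL_2(\Zh)$, with $\vol(U)=1$, and let $U(n)$ be the principal congruence subgroup. For $g\in G$ let $\nu(g)=\prod_p|\det g_p|_p^{-1}\in\Q_{>0}$. We write $\|\cdot\|$ for the maximum norm, $\omega(n)$ for the number of prime factors of $n$, and $w(t)=\exp(-2\pi t)$. The letter $C$ denotes varying absolute constants.

\subsection{The extended Galois image}
Let $\cX$ be the set of isogeny classes of pairs $x=(E,\eta)$, where $\eta$ is an isomorphism from $\A^2$ to the rational adelic Tate module of $E/\Qbar$. The right action $xg=(E,\eta g)$ of $G$ commutes with the Galois action, and a non-CM point has stabilizer $\Q^\times$. Let $j(x)$ be the invariant of the curve with Tate module $\eta(\Zh^2)$, and let $h(x)$ be its absolute logarithmic height. By Faltings' isogeny lemma,
\begin{equation}\label{isog}
h(xg)\ll h(x)+\log(2\nu(g))\qquad(g\in G\cap M_2(\Zh)).
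\end{equation}

Let $x$ be non-CM. Then $\Gamma$ is the group of those $g$ for which $xg$ is conjugate to $x$. If $k$ is the field of definition of the isogeny class, then $[k:\Q]=e$ and $\Gamma/\Q^\times$ is a quotient of $\Gal(\Qbar/k)$. So each projection $\Gamma_p$ fixes a vertex or reverses an edge of the tree of $\mathrm{PGL}_2(\Q_p)$. Let $M$ be the product of the finitely many primes of the second kind. As in \cite{elkies}, we replace $x$ by a translate so that
\[\Gamma_p\subset\Pi_p^{\Z}\OO_p^\times.\]
Here $\OO_p=M_2(\Z_p)$ and $\Pi_p=p$ if $p\nmid M$. If $p\mid M$, then $\OO_p$ consists of the matrices that are upper triangular mod $p$, and $\Pi_p=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. This replacement affects neither $I=I(E)$ nor transitivity. It gives
\begin{equation}\label{det}
\|\gamma_p\|^2\leq p\,|\det\gamma_p|_p\qquad(\gamma\in\Gamma).
\end{equation}
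Now $\Gamma^1=\Gamma\cap U$ is the adelic image over $\Q(j(x))$ with $-1$ adjoined. The extension $\Q(j(x))/k$ has Galois group $W=\Gamma/\Q^\times\Gamma^1$, which $\nu$ embeds in the group of divisors of $M$ modulo squares. We give $\Gamma$ the Haar measure for which $\Gamma^1$ has mass $2/|W|$, so that $\Gamma/\Q^\times$ has mass $1$.

For $p\nmid M$ let $\Sigma_p$ be the set of primitive vectors of $\Z_p^2$. For $p\mid M$ let $\Sigma_p=\Pi_p\Z_p^2\setminus p\Z_p^2$. Put $\Sigma_S=\prod_{p\in S}\Sigma_p$ and $\Sigma=\prod_p\Sigma_p$. The set $\cV$ is the disjoint union of the sets $\prod_p\Pi_p^{i_p}\Sigma_p$, with almost all $i_p$ zero. Hence
\begin{equation}\label{crit}
E\text{ is transitive}\iff|W|=2^{\omega(M)}\text{ and }\Gamma^1\text{ is transitive on }\Sigma.
\end{equation}

\begin{tm}\cite{lombardo}\label{lomb}
The adelic image of a non-CM elliptic curve $E/K$ has index at most $C\big([K:\Q]\max\{1,h(j(E))\}\big)^{C}$.
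\end{tm}

\begin{tm}\cite{fl}\label{finis}
There are constants $J,\epsilon>0$ with the following property. An open subgroup of $\SL_2(\Z_p)$ of level $p^n$ has a subgroup of index at most $J$ which is contained, modulo $p^{\lceil\epsilon n\rceil}$, in the integral points of a proper connected algebraic subgroup of $\SL_2$ over $\Q_p$.
\end{tm}

\subsection{Generating series of heights}
Let $X(n)/\Q$ be the compactification of $\cX/U(n)$. We always take $84\mid n$. The curve has $\varphi(n)$ geometric components, which $G$ permutes through $\det g/\nu(g)$. Each covers the $j$-line with degree $V=\frac12|\SL_2(\Z/n\Z)|$.

Let $\langle x,y\rangle$ be the N\'eron--Tate pairing of $x-(\text{cusp})$ and $y-(\text{cusp})$. It is zero if $x$ and $y$ lie on different components. By the Manin--Drinfeld theorem it does not depend on the cusps chosen. For a Schwartz function $\Phi$ on $M_2(\A)$ that is bi-invariant under $U(n)$, put
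\[F_{x,y}(\Phi,t)=\sum_{g\in G/U(n)}\Phi(g)\,w(\nu(g)t)\,\langle xg,y\rangle.\]
Let $\widehat\Phi(y)=\int\Phi(g)\psi(\tr gy)\,dg$, where $\psi$ is the standard additive character and $M_2(\Zh)$ has mass $1$.

\begin{tm}\cite{gj,kato}\label{gjk}
We have $F_{x,y}(\Phi,t)=-t^{-2}F_{y,x}(\widehat\Phi,1/t)$. If $b(g)$ is the mean of $\langle x^\sigma g,x^\tau\rangle$ over $\sigma,\tau\in\Gal(\Qbar/\Q)$, then for every $X>0$
\begin{equation}\label{sum}
\sum_{g\in G/U(n)}\Phi(g)\frac{w(\nu(g)/X)}{\nu(g)}b(g)=\sum_{g\in G/U(n)}\widehat\Phi(g)\frac{w(\nu(g)X)}{\nu(g)}b(g).
\end{equation}
\end{tm}
\begin{proof}
The Hecke algebra acts on the Jacobian of $X(n)$ through cuspidal representations $\pi$ of weight $2$. The factor attached to $\pi$ is isogenous over $\Q$ to a power of the abelian variety of its newform \cite[Chapter 3]{yzz}. So the Mellin transform of $F_{x,y}$ is $(2\pi)^{-s}\Gamma(s)$ times a sum of Godement--Jacquet integrals over $G$. Each of these is $L(\pi,s-\frac12)$ times a Dirichlet polynomial. The first assertion is their functional equation \cite[Theorem 13.8]{gj}, the sign being the archimedean root number $i^2$.

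The Galois average of $x$ is a rational divisor class. By \cite[Corollary 14.3]{kato} it involves only those $\pi$ with $L(\pi,\frac12)=0$. So the averaged series has integral $0$ over $t\in(0,\infty)$. Splitting this integral at $1/X$ gives \eqref{sum}.
\end{proof}

\subsection{Standard orders}
\begin{definition}
An open order $R=\prod R_p\subset M_2(\Zh)$ is \emph{standard} if each $R_p$ is, for some $k\geq0$, of one of two kinds:
\begin{itemize}
\item \emph{Eichler}: the matrices preserving a given cyclic subgroup of order $p^k$ of $(\Z/p^k\Z)^2$;
\item \emph{toric}: $\Z_p[\alpha]+p^kM_2(\Z_p)$, with $\alpha$ non-scalar mod $p$.
\end{itemize}
Its \emph{level} is $L=[M_2(\Zh):R]=\prod L_p$, where $L_p=p^k$ or $p^{2k}$ respectively.
\end{definition}

\begin{lemma}\label{orders}
Let $R$ be standard of level $L$.
\begin{enumerate}
\item[(a)] The dual of $R$ for the trace form is $R^\vee=\varpi^{-1}R$, with $\varpi\in R$ and $\nu(\varpi)=L$.
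\item[(b)] $m^{-1}R\cap M_2(\Zh)$ is standard, of level at least $L/m^2$.
\item[(c)] For $L\mid n$, the number of $g\in(R\cap G)/U(n)$ with $\nu(g)\leq Y$ and with $xg$ on a given component is $\ll C^{\omega(L)}VY^2/L$.
\item[(d)] For primitive $v\in\Zh^2$, let $r(v)$ be the index of the intersection with $R$ in the module of integral nilpotent matrices killing $v$. The mean of $1/r(v)$ is at most $C^{\omega(L)}L^{-1/4}$.
\item[(e)] If $\beta\in M_2(\Zh)$ has discriminant $D\in\Z\setminus\{0\}$, at most $C^{\omega(L)}|D|^{C}$ cosets $uR^\times\subset U$ satisfy $u^{-1}\beta u\in R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) In the Eichler case take $\varpi_p=\left(\begin{smallmatrix}0&1\\p^k&0\end{smallmatrix}\right)$ in a suitable basis. In the toric case identify $\Z_p^2$ with $\Z_p[\alpha]$, and let $s\in\GL_2(\Z_p)$ be the conjugation. Then $R_p^\vee=M_2(\Z_p)+p^{-k}\Z_p[\alpha]s$, and we take $\varpi_p=p^ks$.

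(b) This replaces $k$ by $\max\{0,k-v_p(m)\}$.

(c) Fix the components $g_L$ of $g$ at the primes dividing $L$. The other components then fill a volume at most $\sum_{m\leq Y/\nu(g_L)}\sigma_1(m)\ll Y^2\nu(g_L)^{-2}$. Up to a factor $C^{\omega(L)}$, the measure $\nu^{-2}d^\times g_L$ is the additive one, so the total volume is $\ll C^{\omega(L)}Y^2/L$. Finally, $\det R^\times$ has index at most $2^{\omega(L)+1}$ in $\Zh^\times$.

(d) If $v_p(r(v))\leq k-t$, then $v$ is a zero mod $p^t$ of a primitive quadratic form. This form is $\det(v,\alpha v)$ in the toric case, and $\det(v,v_0)^2$ in the Eichler case, where $v_0$ generates the subgroup. Such $v$ have proportion $\ll p^{-t/2}$, so the local mean is $\ll p^{-k/2}$.

(e) We count at each $p\mid L$. If $k\leq v_p(4D)$, the total number of cosets is small enough, so suppose $k>v_p(4D)$. In the Eichler case we are counting roots mod $p^k$ of a quadratic form of discriminant $D$, and there are $\ll|D|_p^{-1}$ of them. In the toric case $u^{-1}\beta u\equiv a+b\alpha$, with $b^2\disc\alpha\equiv D$ and $2a+b\tr\alpha\equiv\tr\beta$. This leaves $\ll|D|_p^{-1}$ pairs $(a,b)$. Each determines $u$ up to the centralizer of $b\alpha$ mod $p^k$, in which $R_p^\times$ has index $\ll|b|_p^{-2}\leq|D|_p^{-1}$.
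\end{proof}

\section{A large Galois image is almost self-dual}

We need a form of Mumford's inequality in which the error term is also divided by $V$. It is proved in the appendix.

\begin{proposition}\label{mumford}
There is a $U$-invariant function $\iota(x,y)\geq0$ on pairs of points of $X(n)(\Qbar)$ with the following properties. It vanishes if $x=y$ or if the points lie on different components. In all other cases
\[\langle x,y\rangle=-\iota(x,y)+O\big((h(x)+h(y)+\log n)/V\big).\]
\end{proposition}

In the next four statements, $R$ is a standard order of level $L\mid n$, the points $x,y$ lie in $\cX$, the point $x$ is non-CM, and $H\geq\max\{h(x),h(y),\log n\}$. Sums over $g\in R$ run over $(R\cap G)/U(n)$. Put
\[\cN_{x,y}(R,Y)=\sum_{g\in R,\ \nu(g)\leq Y}\iota(xg,y).\]
Let $a\in[1,\infty]$ be the least $\nu(g)$ such that $g\in R$ and $xg=y$ on $X(n)$.

\begin{lemma}\label{poisson}
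If $x$ and $y$ are isogenous, assume also that $\langle x,x\rangle,\langle y,y\rangle\ll H$. Then
\begin{align}
\cN_{x,y}(R,Y)&\ll C^{\omega(L)}(H+\log Y)\big(Y^{1/2}+Y^{3/2}L^{-1/2}+Y^2L^{-1}\big)&&(Y\geq1),\label{weak}\\
\cN_{x,y}(R,Y)&\ll C^{\omega(L)}H\,Y^{1/2}\big(a^{-1/2}+L^{-1/6}\big)&&(1\leq Y\leq L^{1/3}).\label{far}
\end{align}
\end{lemma}
\begin{proof}
Theorem \ref{gjk} and Lemma \ref{orders}(a) give, for $X\geq1$,
\[\sum_{g\in R}w(\nu(g)/X)\langle xg,y\rangle+\frac{X^2}{L}\sum_{g\in R}w(\nu(g)X/L)\langle y\varpi^{-1}g,x\rangle=0.\]
In each sum, the $g$ for which the two points coincide are the nonzero integer multiples of a single element, if there are any. Apply Proposition \ref{mumford} to the other terms, and bound the errors by \eqref{isog} and Lemma \ref{orders}(c). The terms $\iota$ occur with the same sign in both sums, so we may discard those of the second. We obtain
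\[\cN_{x,y}(R,X)\ll C^{\omega(L)}(H+\log X)\big((X/a)^{1/2}+X^2L^{-1}+X^{3/2}L^{-1/2}+1\big).\]
This gives \eqref{weak}. Since $xmg=xg$ for positive integers $m$, we also have $\cN_{x,y}(R,X)\geq\lfloor\sqrt{X/Y}\rfloor\,\cN_{x,y}(R,Y)$. Taking $X=L^{1/3}$ gives \eqref{far}.
\end{proof}

The bound \eqref{far} saves nothing when $y=x$. In that case we use the fact that a point close to one of its Hecke translates is close to a cusp or to a CM point. In the appendix we deduce the following lemma from the non-isogenous case of \eqref{far}.

\begin{lemma}\label{self}
There is an absolute $B\geq1$ such that, for $1\leq Y\leq n$,
\[\cN_{x,x}(R,Y)\ll C^{\omega(L)}Y^B(HL^{-1/6}+\log n).\]
\end{lemma}

\begin{lemma}\label{norm}
We have $h(x)/42-O(\log n)\leq\langle x,x\rangle\ll h(x)+\log n$.
\end{lemma}
\begin{proof}
The upper bound follows from $\sum_{g\in U/U(n)}\langle xg,x\rangle=0$, Proposition \ref{mumford}, and Lemma \ref{self} with $L=Y=1$.

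Let $x_0$ be the image of $x$ on a component of $X(7)$. This curve has genus $3$ and degree $168$ over the $j$-line, and its canonical class is a rational multiple of a fibre of $j$. So $\langle x_0,x_0\rangle=\frac6{168}h(x)+O(1)$. On the other hand, $\langle x_0,x_0\rangle=\sum_y\langle x,y\rangle$, summed over the $V/168$ points $y$ above $x_0$ on the component of $x$. By \eqref{exact} below, the terms with $y\neq x$ contribute at most $\frac2{168}h(x)+O(\log n)$.
\end{proof}

In particular the extra assumption in Lemma \ref{poisson} always holds.

\begin{proposition}\label{off}
Put $\varepsilon=L^{-1/6}+(\log n)/H$. There is an absolute $\delta>0$ such that, for $1\leq X\leq n$,
\[\sum_{g\in R}\frac{w(\nu(g)/X)}{\nu(g)}\iota(xg,y)\ll C^{\omega(L)}H\big(\varepsilon^\delta+(X/L)^{1/2}+X/L\big).\]
\end{proposition}
\begin{proof}
Put $Y_0=\varepsilon^{-1/(4B)}$ and sum over dyadic ranges of $\nu(g)$. For $\nu(g)>Y_0$ use \eqref{weak}. For $\nu(g)\leq Y_0$ use \eqref{far} if $a>Y_0$. If $a\leq Y_0$, we may take $y=xg_0$ with $g_0\in R$ and $\nu(g_0)=a$. Then $ag_0^{-1}\in R$, so
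\[\cN_{x,y}(R,Y_0)\leq\cN_{y,y}(R,Y_0^2)\ll C^{\omega(L)}H\varepsilon^{1/2}\]
by Lemma \ref{self}.
\end{proof}

Suppose that Theorem \ref{main} is false. Then there is a sequence of intransitive curves with $I\to\infty$ and $e=I^{o(1)}$. We fix such a sequence until the end of Section \ref{sec:trans}.

\begin{definition}
A positive quantity depending on the curve is \emph{small} if it is at most $I^{o(1)}$. It is \emph{large} if it is at least $I^\eta$ for some fixed $\eta>0$.
\end{definition}

We pass to subsequences freely, so any given quantity may be assumed to be small or large. Assertions are meant for all sufficiently late terms. To prove one simultaneously for a family of primes or characters, we apply the argument to a member for which it would fail.

Let $T$ be the set of primes $q>61$ such that $\Gamma^1$ mod $q$ does not contain $\SL_2(\F_q)$. Let $S_0$ be the set of primes at most $61$, and put $N_0=\prod_{p\in S_0\cup T}p$. Then $M\mid N_0$. Each $q\in T$ contributes a factor at least $q$ to $I$, so $N_0\ll I$. Note that $C^{\omega(m)}$ is small whenever $m\leq I^{O(1)}$. Hence $[\Q(j(x)):\Q]=e|W|$ is small, and $h(x)$ is large by Theorem \ref{lomb}.

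We now describe our test functions. Let $R$ be standard of large level $L\leq I^{O(1)}$, and let $N$ be a small integer. Let $Q$ be a set of primes $q\nmid N$ at which $R_q$ is either Eichler of level $q$, or toric of level $q^2$ with $\F_q[\alpha]$ a field. The action on the stable line, respectively on $\F_q^2$, maps $R_q$ onto a field $k_q$ with $L_q$ elements. The kernel is $M_2(\Z_q)\varpi_q$. We regard a character $\theta_q$ of $k_q^\times$ as a function on $M_2(\Q_q)$ that is zero on this kernel and outside $R_q$. Put
\begin{equation}\label{test}
\Phi=\Phi_N\otimes\bigotimes_{q\in Q}\theta_q\otimes\bigotimes_{p\nmid N,\ p\notin Q}\one_{R_p}.
\end{equation}
Here $\Phi_N$ is a function of the components at the primes dividing $N$. It is bounded by $1$, supported on $N^{-1}R$, and invariant under translation by $NR$. Let $L_\theta=\prod_{\theta_q\neq1}L_q$ and
\[Z(\Phi)=\int_\Gamma\Phi(\gamma)\frac{w(\nu(\gamma)/L^{3/4})}{\nu(\gamma)}\,d\gamma.\]

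\begin{proposition}\label{dual}
If $|Z(\Phi)|\geq I^{-o(1)}$, then $L_\theta$ is small, and there is $\gamma\in\Gamma$ such that $\widehat\Phi(\gamma)\neq0$ and $L\nu(\gamma)$ is small.
\end{proposition}
\begin{proof}
Take $n=84N^2L$. By Lemma \ref{norm}, $\langle x,x\rangle\asymp h(x)$.

Let $R'\supset R$ be standard of level $L'$. Let $g_0$ be $N^{-1}$ or $N^{-1}\varpi^{-1}$, and put $m(g)=\nu(g)/\nu(g_0)$. Let $f$ be a function on $G/U(n)$ with $|f|\leq\one_{g_0R'}\,w(m/Y)/m$, where $1\leq Y\leq n$. We claim that, for some fixed $\delta\in(0,\frac14)$,
\begin{equation}\label{diag}
\frac{e}{\langle x,x\rangle}\sum_gf(g)b(g)=\int_\Gamma f\,d\gamma+O\Big(I^{o(1)}\big(L'^{-\delta}+(Y/L')^{1/2}+Y/L'\big)\Big).
\end{equation}
Indeed, $x^\sigma$ and $x^\tau$ are isogenous with probability $1/e$. In that case $x^\tau=x^\sigma\gamma$, with $\gamma$ equidistributed in $\Gamma/\Q^\times$. Moreover $x^\sigma g=x^\tau$ on $X(n)$ exactly for $g\in\Q^\times\gamma U(n)$. These terms give the integral. The others are bounded by Proposition \ref{mumford}, Lemma \ref{orders}(c) and Proposition \ref{off}, applied to $x^\sigma g_0$ and $x^\tau$.

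On $\Gamma\cap g_0R'$ the function $m$ takes integer values in $|W|$ square classes, each value on a set of mass at most $2/|W|$. Hence
\begin{equation}\label{tail}
\int_{\Gamma\cap g_0R',\ m\geq m_0}\frac{d\gamma}{m(\gamma)}\ll m_0^{-1/2}.
\end{equation}

Multiply \eqref{sum}, with $X=L^{3/4}$, by $e/\langle x,x\rangle$. By \eqref{diag} with $g_0=N^{-1}$, the left side is $Z(\Phi)+O(I^{-\eta})$ for some $\eta>0$.

For the right side we compute the local transforms. If $\theta_q=1$, its transform is $L_q^{-1}\one_{\varpi^{-1}R_q}-L_q^{-2}\one_{\varpi^{-1}M_2(\Z_q)}$. If $\theta_q\neq1$, the transform is a Gauss sum, bounded by $L_q^{-3/2}\one_{\varpi^{-1}M_2(\Z_q)}$. So $\widehat\Phi$ is a sum of terms indexed by the subsets $D\subset Q$ that contain every $q$ with $\theta_q\neq1$. Put $L_D=\prod_{q\in D}L_q$, and let $R'$ be $R$ made maximal at $D$. The term indexed by $D$ is bounded by
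\[N^4L^{-1}L_\theta^{1/2}L_D^{-1}\,\one_{N^{-1}\varpi^{-1}R'}.\]
Apply \eqref{diag} with $m=N^2L\nu$, $Y=N^2L^{1/4}$ and $L'=L/L_D$. The error is
\[\ll I^{o(1)}L_D^{-1/2}\big((L_D/L)^\delta+L_D^{1/2}L^{-3/8}+L_DL^{-3/4}\big)\ll I^{o(1)}L^{-\delta}.\]
Let $m_0\geq1$ be the least value of $m$ on the part of $\Gamma$ where $\widehat\Phi\neq0$, with $m_0=\infty$ if that part is empty. By \eqref{tail},
\[|Z(\Phi)|\ll I^{o(1)}(m_0L_\theta)^{-1/2}+I^{-\eta}\]
for some $\eta>0$, and the proposition follows.
\end{proof}

\section{A large Galois image is transitive}\label{sec:trans}

Call a standard order $R$ \emph{adapted} if its level is large and $\Gamma^1\cap R^\times$ has small index in $\Gamma^1$. Its level is then at most $I^{1+o(1)}$.

\begin{lemma}\label{group}
For $p\nmid N_0$, the subgroup $\SL_2(\Z_p)$ of $U$ lies in $\Gamma^1$. There is an adapted order $R$, maximal outside $N_0$, such that $[\Gamma^1_p:\Gamma^1_p\cap R_p^\times]\leq4J$ for all $p$.
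\end{lemma}
\begin{proof}
The first statement holds because $\mathrm{PSL}_2(\F_p)$ is not a subquotient of $\GL_2(\Z_q)$ for $q\neq p$; see \cite[IV.3.4]{serre68}.

Let $p^{n_p}$ be the level of $\SL_2(\Z_p)\cap\Z_p^\times\Gamma_p^1$, and put $m=|\GL_2(\Z/N_0\Z)|$. Take a commutator of two $m$-th powers in $\Gamma^1$. Its components outside $N_0$ can be removed by the first statement. Its component at each $p\mid N_0$ is pro-$p$, so each of these components lies in $\Gamma^1$ separately. It follows that $\Gamma^1$ contains the commutators of the congruence subgroup of $\SL_2(\Z_p)$ of level $p^t$, where $t=n_p+v_p(m)+2$. Hence it contains the congruence subgroup of level $p^{2t+2}$. Since $\det\Gamma^1$ has index at most $e|W|$, we get $I\leq e\,(2\prod p^{n_p})^{O(1)}$. So $\prod p^{n_p}$ is large.

A proper connected subgroup of $\SL_2$ is a torus or lies in a Borel subgroup over $\Q_p$. The elements of $\Gamma_p^1$ with square determinant have index at most $4$. So Theorem \ref{finis} provides $R_p$, with $k=\lceil\epsilon n_p\rceil$.
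\end{proof}

We distinguish two cases, and fix an adapted order $R$ in each.
\begin{itemize}
\item[I)] \emph{$N_0$ is small.} Take $R$ from Lemma \ref{group}, and put $S_1=S_0\cup T$.
\item[II)] \emph{$N_0$ is large.} Put $S_1=S_0$ and take $R$ maximal outside $T$. For $q\in T$ dividing $M$, put $R_q=\OO_q$. For other $q\in T$, if some line of $\F_q^2$ has a $\Gamma^1$-orbit of size at most $60$, take its Eichler order. Otherwise $\Gamma^1$ mod $q$ normalizes a non-split Cartan subgroup \cite[\S2]{serre72}, and we take the corresponding toric order of level $q^2$.
\end{itemize}

\begin{lemma}\label{reverse}
If $R'$ is adapted, with dual $\varpi^{-1}R'$, then $\Gamma$ contains an element $\varpi^{-1}r$ with $r\in R'$ and $\nu(r)$ small.
\end{lemma}
\begin{proof}
Apply Proposition \ref{dual} to $\one_{R'}$. The subgroup $\Gamma^1\cap R'^\times$ alone contributes at least $I^{-o(1)}$ to $Z(\one_{R'})$.
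\end{proof}

The next lemma handles the possibility that almost all of the level of $R$ is a high power of one prime.

\begin{lemma}\label{deep}
Suppose that $p$ is small and $R_p$ has large level. Then $R_p=\Z_p[\alpha]+p^kM_2(\Z_p)$, where $F=\Q_p[\alpha]$ is a field and $|\disc\alpha|_p^{-1}$ is small. Every $\gamma_p=c+c's\in\Gamma_p$, with $c,c'\in F$, satisfies
\[\min\{|c|,|c'|\}\leq I^{o(1)}p^{-k}\|\gamma_p\|.\]
\end{lemma}
\begin{proof}
We are necessarily in Case I. We first show that no subgroup of small index in $\Gamma^1$ preserves a cyclic subgroup of large order $p^t$. Otherwise Lemma \ref{reverse}, applied to its Eichler order, gives $\gamma$ with $\|\gamma_p\|\geq I^{-o(1)}p^t$ and $|\det\gamma_p|_p\leq p^t$. This contradicts \eqref{det}.

So $R_p$ is toric, and the characteristic polynomial of $\alpha$ has no root modulo a large power of $p$. This proves the first assertion. In particular $\|c+c's\|$ and $\max\{|c|,|c'|\}$ agree up to small factors.

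By the first paragraph, some $\gamma'\in\Gamma^1\cap U(p^2)$ is non-scalar modulo a small power of $p$. Taking logarithms shows that the same holds for $\beta=(\gamma_p')^{m}$, where $m=\lceil4J\rceil!$. Every $\Gamma_p$-conjugate of $\beta$ is an $m$-th power in $\Gamma_p^1$, so it lies in $R_p$. Write $\beta\equiv b$ and $\gamma_p\beta\gamma_p^{-1}\equiv b'\pmod{p^k}$, with $b,b'\in\Z_p[\alpha]$. Then
\[\gamma_pb-b'\gamma_p=c(b-b')+c'(\bar b-b')s\]
has norm at most $p^{-k}\|\gamma_p\|$. One of $|b-b'|$ and $|\bar b-b'|$ is at least $|b-\bar b|\geq I^{-o(1)}$, and the inequality follows.
\end{proof}

\begin{proposition}\label{local}
Let $N$ be small and divisible by the primes of $S_1$, and let $p\mid N$. For any primitive $v,v'\in\Z_p^2$ there is $\gamma\in\Gamma$ such that
\[\gamma_pv\equiv v'\pmod N,\qquad\gamma_q\equiv1\pmod N\ \ (q\mid N,\ q\neq p),\qquad\gamma_q\in R_q^\times\ \ (q\nmid N).\]
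\end{proposition}
\begin{proof}
We first choose an auxiliary adapted order $R'$, of level $L'$.
\begin{itemize}
\item[(i)] If $R$ made maximal at $p$ still has large level, let $R'$ be this order.
\item[(ii)] Otherwise Lemma \ref{deep} applies. Put $R_p'=\Z_p[\alpha]+p^{\lfloor k/2\rfloor}M_2(\Z_p)$, and take $R'$ maximal elsewhere.
\end{itemize}
Suppose that no such $\gamma$ exists. Let $\phi=\one_{v+N\Z_p^2}-\one_{v'+N\Z_p^2}$. Define $\Phi$ as in \eqref{test} for the order $R'$, with
\[\Phi_p(g)=\phi(gv)\one_{N^{-1}R'_p}(g),\qquad\Phi_q=\one_{R_q'\cap(1+NM_2(\Z_q))}\quad(q\mid N,\ q\neq p),\]
with $Q=\{q\in T:q\nmid N\}$, and with all $\theta_q=1$.

Let $\Delta$ be the group of $\gamma\in\Gamma$ with $\gamma_q\in\GL_2(\Z_q)$ for all $q\neq p$. For $u\in\prod_{q\mid N}\Z_q^\times$ put $\Phi^u(g)=\Phi(ug)$ and $f(u)=\int_\Delta\Phi^u\nu^{-1}d\gamma$. An element of $\Gamma$ in the support of $\Phi^u$ has the form $m\gamma$, where $m$ is a positive integer prime to $NN_0$, $\gamma\in\Delta$, and $\nu(\gamma)\in\{p^{-1},1,p\}$. Therefore
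\[Z(\Phi^u)=\sum_{(m,NN_0)=1}m^{-2}f(um)+O(p^2L'^{-3/8}).\]
By our assumption $\Phi\geq0$ on $\Delta$. Also $\Phi=1$ on $\Gamma^1\cap R'^\times\cap U(N)$, so $f(1)\geq I^{-o(1)}$. Choose $u$ maximizing $|f|$. Since $\sum_{m\geq2}m^{-2}<1$, we get $|Z(\Phi^u)|\geq I^{-o(1)}$. By Proposition \ref{dual}, there is $\gamma\in\Gamma$ in the support of $\widehat{\Phi^u}$ with $L'\nu(\gamma)$ small.

The function $\phi$ is supported on $\Z_p^2$ and has integral $0$, so its Fourier transform vanishes on $\Z_p^2$. By Fourier inversion applied to $\phi(gv)$,
\[\gamma_p\in vz^{t}+NR_p'^\vee\quad\text{for some }z\in\Q_p^2\text{ with }p\leq\|z\|\leq N.\]
Thus $\gamma_p$ is close to a matrix of rank one. In case (i), $\|\gamma_p\|=\|z\|$ and $|\det\gamma_p|_p\leq\|z\|/p$. This contradicts \eqref{det}.

In case (ii), write $vz^t=c_0+c_0's$ and $\gamma_p=c+c's$. Since $\det(vz^t)=0$, we have $|c_0|=|c_0'|$, so $|c_0|$ and $|c_0|^{-1}$ are both small. We may assume from the outset that $N$ is divisible by a suitable small power of $p$, depending only on $\disc\alpha$. Then the formula for $R_p'^\vee$ gives $|c|=|c_0|$ and $|c'|\leq I^{o(1)}p^{k/2}$. Lemma \ref{deep} now forces $|c'|<|c|$. So $\|\gamma_p\|$ is small. At the other primes $\gamma$ lies in $N^{-1}M_2(\Zh)$. Hence $\nu(\gamma)\geq I^{-o(1)}$ and $L'\nu(\gamma)$ is large, a contradiction.
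\end{proof}

If $v,v'$ both lie in $\Sigma_p$, or both lie outside it, then the element $\gamma$ lies in $\Gamma^1$. Otherwise $\nu(\gamma)=p^{\pm1}$. Treating one prime at a time, we obtain:
\begin{equation}\label{smalllevel}
\parbox{0.85\textwidth}{$\Gamma^1$ is transitive on $\Sigma$ modulo every small integer, and every small prime factor of $M$ lies in $W$.}
\end{equation}

\begin{lemma}\label{frattini}
Let $S\supset S_1$ be a set of primes with small product. Put $N_S=\prod_{p\in S}p^{11}$ and $\Gamma^S=\{\gamma\in\Gamma^1:\gamma_q\in R_q^\times\text{ for }q\notin S\}$. Then $\Gamma^S$ is transitive on $\Sigma_S$. For every $m\geq1$, the closed subgroup generated by the $m$-th powers in $\Gamma^S$ moves each $v\in\Sigma_S$ to each $v'\equiv v\pmod{mN_S}$.
\end{lemma}
\begin{proof}
The image of $\Gamma^S\cap U(\prod_Sp^2)$ in $\prod_S\GL_2(\Z_p)$ is a product of pro-$p$ groups $G_p$. By Proposition \ref{local}, the $G_p$-orbit of $v_p$ mod $p^{11}$ has at least $p^{20}/p^8>p^{11}$ elements. So for some $i<11$, the stabilizer of $v_p$ mod $p^i$ is transitive on the $p^2$ lifts mod $p^{i+1}$.

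Suppose $g\in G_p$ and $gv_p=v_p+p^iz$. Since $g\equiv1\pmod{p^2}$, we have $g^tv_p\equiv v_p+tp^iz\pmod{tp^{i+1}}$. Successive approximation with $t=m,mp,mp^2,\dots$ proves the second assertion. The first follows from the case $m=1$ and Proposition \ref{local}.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
We show that the curves of our sequence are eventually transitive, which is a contradiction. In Case I this follows from \eqref{crit}, \eqref{smalllevel}, Lemma \ref{group}, and Lemma \ref{frattini} with $S=S_1$. Case II requires three claims.

\medskip
\noindent{\sc Claim 1:} \emph{We have $|W|=2^{\omega(M)}$. If $q\in T$ does not divide $M$, then $R_q$ is toric. If $q\in T$ divides $M$, then $\Gamma^1$ mod $q$ contains an element of order $q$.}

Let $q\in T$ and let $\ell\subset\F_q^2$ be a line with orbit of size at most $60$. We show that $q\mid M$, that $q\in W$, and that $\ell$ is the line stable under $\OO_q$. If $q$ is small, this follows from Proposition \ref{local}: the orbits on lines have size $q+1$ if $q\nmid M$, and sizes $1$ and $q$ if $q\mid M$.

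If $q$ is large, apply Lemma \ref{reverse} to the Eichler order of $\ell$. We obtain $\gamma$ with $\nu(\gamma)=m/q$, where $m$ is small and hence prime to $q$. Then $\gamma_q$ reverses the edge defined by $\ell$. So $q\mid M$, and $\ell$ is the standard line. The primes dividing $m$ to an odd power are small divisors of $M$, so they lie in $W$ by \eqref{smalllevel}. Hence $q\in W$.

Together with \eqref{smalllevel} this gives the first two assertions. The third holds because a subgroup of $\GL_2(\F_q)$ with exactly one stable line has order divisible by $q$.

\medskip
\noindent{\sc Claim 2:} \emph{Let $S_0\subset S\subset S_0\cup T$, and suppose $S$ has small product. Then $\Gamma^1$ is transitive on $\Sigma_S\times\prod_{q\in T\setminus S}(\Sigma_q\bmod q)$.}

The second factor is a torsor under $\cA=\prod_{q\in T\setminus S}k_q^\times$, and $\Gamma^S$ acts on it through a homomorphism to $\cA$. Let $\Theta$ be the group of characters of $\cA$ that are trivial on the stabilizer in $\Gamma^S$ of a point of $\Sigma_S$. By Lemma \ref{frattini}, $\Theta$ does not depend on the point. By the same lemma, a character $\theta\in\Theta$ of order $m$ is trivial on $\Gamma^S\cap U(N)$, where $N=m_SN_S$ and $m_S$ is the $S$-part of $m$.

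Suppose that $m_S$ is small. Make $R$ maximal at $S$, and take the test function \eqref{test} with $\Phi_N=\one_{1+NM_2}$, with $Q=T\setminus S$, and with the components $\theta_q$ of $\theta$. Then
\[Z(\Phi)=\sum_{(t,N_0)=1}c_t\,t^{-2}w(t^2/L^{3/4}),\qquad c_t=\int_{\Gamma^S}\Phi(t\gamma)\,d\gamma.\]
Here $c_1\geq I^{-o(1)}$ is the mass of $\Gamma^S\cap U(N)$, and $|c_t|\leq c_1$. So $|Z(\Phi)|\gg c_1$, and $L_\theta$ is small by Proposition \ref{dual}.

The \emph{support} of a subgroup $\Theta'\subset\Theta$ is the set of primes at which some member is nontrivial. At each such prime at least half of the members are nontrivial. Averaging $\log L_\theta$ over $\Theta'$, we see that the support has small product whenever the exponent of $\Theta'$ has small $S$-part.

This applies to the subgroup of elements of squarefree order. Let $D_1$ be its support. Restriction to $\prod_{q\in D_1}k_q^\times$ is injective on the elements of prime order, hence on all of $\Theta$. So $|\Theta|$ is small, and therefore the support $D$ of $\Theta$ also has small product.

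By the definition of $\Theta$ and Lemma \ref{frattini}, every $\Gamma^S$-orbit is a union of fibres of the projection to
\[(\Sigma_S\bmod|\Theta|N_S)\times\prod_{q\in D}(\Sigma_q\bmod q).\]
By \eqref{smalllevel}, $\Gamma^1$ is transitive on this quotient. This proves the claim.

\medskip
\noindent{\sc Claim 3:} \emph{Let $q\in T$ with $q>24e+1$, and let $\Delta_q$ be the group of elements of $\Gamma^1$ that are trivial away from $q$. For $v\in\Sigma_q$, the orbit $\Delta_qv$ contains $v+q\Z_q^2$.}

We use inertia, as in \cite{serre72,smith}. The group $\Delta_q$ is normal in $\Gamma_q$. Since $W$ has exponent $2$, the curve is semistable over an extension $F$ of $\Q_q^{nr}$ of degree $e_0\leq12e<(q-1)/2$.

Suppose first that the reduction is ordinary or multiplicative. Then inertia contains an element $\sigma$ with eigenvalues $1,\lambda$ mod $q$, where $\lambda^2\neq1$. Its square lies in no non-split Cartan subgroup, so $q\mid M$. Put $\fP=\Pi_q\OO_q$, and take $u\in\Gamma^1$ of order $q$ mod $q$. Both $\sigma^2$ and $u^2$ lie in $R^\times$. So their commutator is pro-$q'$ at each $q'\in T$, and has order prime to $q$ at $S_0$. Its components outside $N_0$ can be removed by Lemma \ref{group}. Hence its $q$-component lies in $\Delta_q$.

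It follows that $\Delta_q\cap(1+\fP)$ has nonzero image in $\fP/\fP^2$. This image is stable under $\sigma$, which has two distinct eigenlines there. It is also stable under an element of $\Gamma_q\cap\Pi_q\OO_q^\times$, which swaps them. So the image is everything. Taking commutators and $q$-th powers, we find for each $i\geq1$ and each $v\in\Sigma_q$ an element $g\in\Delta_q\cap(1+\fP^i)$ with $(g-1)v\notin\fP^{i+1}v$. Each $\fP^iv/\fP^{i+1}v$ has order $q$, and $\fP v=q\Z_q^2$. The claim follows in this case.

Suppose now that the reduction is supersingular. Then wild inertia acts through $\Delta_q$. Normalize the valuation of $q$ to be $1$, and let $\mu\in e_0^{-1}\Z\cap(0,1]$ be the valuation of the Hasse invariant, truncated at $1$. The Newton polygon of $[q]$ on the formal group is the lower hull of $(1,1)$, $(q,\mu)$ and $(q^2,0)$.

If $\mu=1$, every point of order $q^i$ has valuation $1/(q^{2i-2}(q^2-1))$. Since $(q^2-1)/e_0>q-1$, no line is stable, so $R_q$ is toric. Wild inertia is then trivial mod $q$. Its orbits on points of order $q^i$ have size at least $q^{2i-2}$, as required.

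If $\mu<1$, then $\mu<q/(q+1)$ and there is a canonical subgroup. A point of order $q^i$ whose multiples meet this subgroup trivially has valuation $\mu/(q^{2i-1}(q-1))$. So its wild orbit has size at least $q^{2i-1}$. The case $i=1$ shows that $q\mid M$ and that the stable line is the canonical one. Hence the orbit of each $v\in\Z_q^2\setminus\Pi_q\Z_q^2$ contains $v+\Pi_q\Z_q^2$. Conjugating by an element of $\Gamma_q\cap\Pi_q\OO_q^\times$ gives the claim.

\medskip
We now finish the proof. By Claim 2, $\Gamma^1$ is transitive on $\Sigma_{S_0}\times\prod_{q\in T}(\Sigma_q\bmod q)$. For each $q\in T$, the stabilizer of a point is transitive on the fibre $v_q+q\Z_q^2$. This follows from Claim 2 with $S=S_0\cup\{q\}$ if $q\leq24e+1$, and from Claim 3 otherwise. The finite quotients of these fibres have coprime cardinalities for different $q$, so the stabilizer is transitive on their product. By Lemma \ref{group}, $\Gamma^1$ is transitive on $\Sigma$. Claim 1 and \eqref{crit} complete the proof.\qed

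\section{The bounds for orbits and for torsion}

Let $E/K$ be non-CM, with $[K:\Q]=d$. Let $\Lambda\subset\A^2$ be its Tate module, and let $\Gamma_K\subset\Gamma^1$ be the image of $\Gal(\Qbar/K)$. Since $K\supset k$,
\begin{equation}\label{index}
[\Gamma:\Q_{>0}\Gamma_K]=|W|\,[\Gamma^1:\Gamma_K]\leq2d/e.
\end{equation}
In particular $[\GL(\Lambda):\Gamma_K]\leq2dI(E)/e$.

\begin{proof}[Proof of Theorem \ref{orbits}]
The primitive vectors of $\Lambda$ surject onto the points of order $n$, and they are in bijection with $\cV/\Q_{>0}$. If $E$ is transitive, there are at most $2d/e$ orbits by \eqref{index}. Otherwise there are at most $[\GL(\Lambda):\Gamma_K]\leq2Cde^{\kappa-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Write $E(K)_{tors}=\Lambda'/\Lambda$, and let $t$ be its order. The subgroup of $\GL(\Lambda)$ fixing $\Lambda'/\Lambda$ pointwise has index $\gg t^2/\log\log(3t)$. If $E$ is not transitive, Theorem \ref{main} therefore gives the second bound, after the constants are enlarged.

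Suppose that $E$ is transitive. For each $p$ let $\Lambda_p''$ be the smallest lattice $\Pi_p^i\Z_p^2$ containing $\Lambda_p'$. Choose $v\in\Lambda'$ with $v_p\notin\Pi_p\Lambda_p''$ for all $p$. By transitivity, $\Gamma^1v=\prod_p(\Lambda_p''\setminus\Pi_p\Lambda_p'')$. Its relative measure in $\Lambda''$ is
\[\prod_{p\mid M}(1-p^{-1})\prod_{p\nmid M}(1-p^{-2})\geq\frac6{\pi^2|W|}.\]
On the other hand $\Gamma_Kv\subset v+\Lambda$, which has relative measure at most $1/t$. Now \eqref{index} gives $t\leq\pi^2d/(3e)$.

Non-CM $\Q$-curves thus have $O(d)$ torsion points. Every CM curve is a $\Q$-curve, and for CM curves the stated upper limit is the main theorem of \cite{cp}.
\end{proof}

\appendix
\section{Local heights on $X(n)$}

It remains to prove Proposition \ref{mumford} and Lemma \ref{self}. Let $X$ be a geometric component of $X(n)$. Sums over $v$ run over the places of a sufficiently large number field, weighted as in the absolute height. At finite places we use potential theory on Berkovich curves \cite{thuillier,zhang}.

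Let $\mu_0$ be the Fubini--Study probability measure on the $j$-line if $v$ is infinite, and the Dirac mass at the Gauss point otherwise. Put $\mu=j^*\mu_0/V$. Let $G_v(x,y)$ be the symmetric Green function on $X$ defined by
\[-dd^c_yG_v=\delta_x-\mu,\qquad\int G_v(x,y)\,d\mu(y)=0.\]
Let $G_v^0$ be the corresponding function on the $j$-line. It is minus the logarithm of the chordal distance, plus a constant at the infinite places. Counting multiplicities,
\begin{equation}\label{fibre}
\sum_{j(y)=z}G_v(x,y)=G_v^0(j(x),z).
\end{equation}
Apply the local decomposition of the N\'eron--Tate pairing to $x-j^*(z)/V$ and $y-j^*(z')/V$. For $x\neq y$ this gives
\begin{equation}\label{exact}
\langle x,y\rangle=-\sum_vG_v(x,y)+\frac{h(x)+h(y)+O(1)}V\leq\frac{h(x)+h(y)+O(\log n)}V,
\end{equation}
where the inequality comes from the next lemma.

\begin{lemma}\label{green}
We have $G_v\geq-c_v/V$, where $c_v=C\log n$ if $v$ is infinite, $c_v=8\log p$ if $v\mid p\mid n$, and $c_v=0$ otherwise.
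\end{lemma}
\begin{proof}
Let $v$ be infinite. The form $j^*\mu_0$ is at most a constant times the hyperbolic area form. So Selberg's bound $\lambda_1\geq3/16$ \cite{selberg} gives an absolute spectral gap $\lambda>0$ for the Laplacian relative to $j^*\mu_0$.

Let $r(x,y)$ be the kernel defined by $(-dd^c_y+j^*\mu_0)\,r=\delta_x$, and let $r_i$ be its iterates. They are nonnegative by the maximum principle. The sum of $r$ over a fibre is the analogous kernel on the $j$-line, so $r(x,\cdot)$ has bounded norm in $L^2(j^*\mu_0)$. Hence $|r_i-1/V|\ll(1+\lambda)^{-i}$ for $i\geq2$. Now $G_v=\sum_{i\geq1}(r_i-1/V)$. Use $r_i\geq0$ for $i\leq C\log V$, and the exponential bound for larger $i$.

Let $v\mid p$. By the minimum principle in each variable, it is enough to bound $G_v$ on pairs of points $\xi_i$ above the Gauss point. If $p\nmid n$, there is one such point and the value is $0$.

Otherwise write $n=p^km$ with $p\nmid m$. We use the regular model over $W(\overline\F_p)[\zeta_{p^k}]$ of \cite[Theorem 13.7.6]{km}. Its special fibre is reduced and has $\ell=p^{k-1}(p+1)$ components $C_i$, which correspond to the $\xi_i$. Every component passes through all $t=(p-1)|\SL_2(\Z/m\Z)|/24$ supersingular points.

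Write $G_v(\xi_1,\xi_i)=a_i\log p/\varphi(p^k)$. Then $\sum a_i=0$, and $Z=\sum a_iC_i$ satisfies $Z\cdot C_i=1/\ell-\delta_{1i}$. If $a_i$ is minimal, then
\[\frac1\ell\geq\sum_{i'\neq i}(a_{i'}-a_i)\,C_{i'}\cdot C_i\geq-t\ell a_i.\]
Finally $\varphi(p^k)t\ell^2=V(p^2-1)/(12p)\geq V/8$.
\end{proof}

Put $G_v^+=G_v+c_v/V$ and $\iota=\sum_vG_v^+$. Proposition \ref{mumford} now follows from \eqref{exact}.

We next compare $G_v^+$ with local Green functions. Let $D$ be an open disc $|j-z|<r\leq1$, with $|z|\leq1$ if $v$ is finite. We also allow the cusp disc, given in terms of the Tate parameter by $|q|<1$ at finite places and by $|q|<\exp(-4\pi)$ at infinite places. Let $g_D$ and $g$ be the Dirichlet Green functions of $D$ and of $j^{-1}(D)$, extended by zero.

The maximum principle gives $G_v^+\geq g$. At infinite places we enlarge $C$ to absorb the potential of $\mu$, which is $O(1/V)$. The sum of $g$ over a fibre is $g_D$. So by \eqref{fibre}, for any set $Y\not\ni x$ of points in an unramified fibre $j^{-1}(z')$,
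\begin{equation}\label{upper}
\sum_{y\in Y}G_v^+(x,y)\leq\sum_{y\in Y}g(x,y)+(G_v^0-g_D)(j(x),z')+c_v.
\end{equation}
By continuity this includes the case $z'=j(x)$.

\begin{lemma}\label{discs}
Let $v$ be finite and $|z|\leq1$. Put $\rho=|z(z-1728)|$ if $z\neq0,1728$, and $\rho=1$ otherwise. If $r\leq(|6n|\rho)^C$, then each component of the preimage of $|j-z|<r$ in $X$ contains exactly one point above $z$.
\end{lemma}
\begin{proof}
Consider the family $E_t:y^2=x^3+ax+b$. If $z=0$ take $(a,b)=(t,1)$, and if $z=1728$ take $(a,b)=(1,t)$. Otherwise take $a=-3j(j-1728)$ and $b=-2j(j-1728)^2$ with $j=z+t$. Let $\Delta_0$ be the discriminant of $E_0$. For $|t|<|6n|^2|\Delta_0|$, the change of variables that makes $E_0$ smooth also makes $E_t$ smooth, and congruent to $E_0$ modulo an ideal $\mathfrak a$ with $|\mathfrak a|<|6n|^2$.

A point of $E_0[n]$ lifts by smoothness to a section $P$ of the family, and $nP$ lies in the kernel of reduction mod $\mathfrak a$. We can divide $nP$ by $n$ in the formal group, using the formal logarithm if $v\mid n$. This corrects $P$ to an $n$-torsion section. So $E_t[n]$ is constant on the $t$-disc. Each component in question is therefore the image of a $t$-disc in which only $t=0$ lies above $z$.
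\end{proof}

At an infinite place the same conclusion holds for any disc that contains no branch point other than possibly its centre.

\begin{proof}[Proof of Lemma \ref{self}]
Write $g$ as an integer times a primitive matrix, and use Lemma \ref{orders}(b). It then suffices to fix $m\leq n$ and to prove
\[\sum_vu_v\lesssim C^{\omega(L)}(HL^{-1/6}+\log n),\qquad u_v=\sum_gG_v^+(x,xg).\]
Here $g\in R$ runs over the cosets that are primitive in $M_2(\Zh)$, have $\nu(g)=m$, and have $xg\in X\setminus\{x\}$. The sign $\lesssim$ allows a factor $(2m)^{O(1)}$. Put $j=j(x)$, and let $\Psi_m$ be the modular polynomial. The points $xg$ lie above the roots of $\Psi_m(j,\cdot)$, and each occurs at most twice.

Let $\mathcal Z$ consist of $0$, $1728$ and, if $m>1$, the roots of $\Psi_m(z,z)$. Let $\mathcal Z'$ consist of $\mathcal Z$ and the roots of $\Psi_m(z,\cdot)$ for $z\in\mathcal Z$. These are algebraic integers, and their number and heights are $\lesssim1$. So we can choose $t_v\geq c_v$, zero for almost all $v$, with $\sum t_v\lesssim\log n$ and with the following properties:
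\begin{itemize}
\item the open discs of radius $r_v=\exp(-t_v)$ about the points of $\mathcal Z'$ are disjoint and satisfy the conclusion of Lemma \ref{discs};
\item $r_v$ is at most $|6nm|_v$, and at most the absolute value of the leading coefficient of $\Psi_m(z,z)$ if $m>1$.
\end{itemize}

\emph{Places near a cusp.} Suppose that $|j|_v>1$ with $v$ finite, or that $\log|j|_v>(2m)^C$ with $v$ infinite. Then $x$ lies in a disc above the cusp disc, with coordinate $\tau=q^{1/n}$ and centre a cusp $P$. Put $R'=m^{-1}R\cap M_2(\Zh)$. Let $l_P$ be the order of the stabilizer of $P$ in $R'^\times/\pm U(n)$.

The points $xg$ in one fibre of $j$ lie in a single $R'^\times$-orbit. The part of this orbit inside our disc, if nonempty, has coordinates $\zeta\tau^{a/b}\mu_{l_P}$, where $ab=m$ and $\zeta^{nm}=1$. The sum of the Green function of the disc over these points, omitting $x$, is at most $-l_P\log|\tau|+O(t_v)$. Using \eqref{upper} and $G_v^+\geq g$, we get
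\[u_v\lesssim t_v+l_PG_v^+(x,P).\]
Since $\langle x,P\rangle=0$, we have $\iota(x,P)\ll H/V$. Moreover $\sum_Pl_P/V$ is the mean in Lemma \ref{orders}(d) for $R'$. So these places contribute $\lesssim\log n+C^{\omega(L)}HL^{-1/4}$.

\emph{The other places.} Here we have
\begin{equation}\label{crude}
u_v\lesssim t_v+\max_{z\in\mathcal Z}\log^+|j-z|^{-1}.
\end{equation}
For $m>1$ this follows from \eqref{fibre} and the factorization of $\Psi_m(j,j)$. For $m=1$ it follows from \eqref{upper}, applied to the disc centred at $j$ given by Lemma \ref{discs} or its archimedean analogue.

Put $r_v'=\exp(-(2m)^Ct_v)$. We take $C$ so large that, for $z\in\mathcal Z$ and $|z_1-z|<r_v'$, every root of $\Psi_m(z_1,\cdot)$ is at distance less than $r_v$ from $\mathcal Z'$. If $j$ is at distance at least $r_v'$ from $\mathcal Z$, then $u_v\lesssim t_v$ by \eqref{crude}.

Otherwise $|j-z|<r_v'$ for some $z\in\mathcal Z$. Let $\mathcal B\subset X$ be the component containing $x$ above the disc of radius $r_v$ about $z$. Let $P$ be its unique point above $z$. If no $xg$ lies in $\mathcal B$, then $u_v\lesssim t_v$ by \eqref{upper}.

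Suppose that $xg\in\mathcal B$. The element $g$ defines a morphism $X(nm)\to X(n)$. Let $\mathcal B'\subset X(nm)$ be the component containing $x$ above the disc of radius $r_v'$, and choose $P'\in\mathcal B'$ above $z$. Then $P'$ lies above $P$. The set $\mathcal B'g$ is connected, lies above our disjoint discs, and meets $\mathcal B$. So it is contained in $\mathcal B$, and $P'g=P$. Thus $P$ is a CM point with a non-scalar endomorphism of degree $m$ that lies in $R$. Also $G_v^+(x,P)\geq\frac13\log(r_v/|j-z|)$, because $P$ has ramification index at most $3$. Hence \eqref{crude} gives
\[u_v\lesssim t_v+G_v^+(x,P).\]

By Lemma \ref{orders}(e), such points $P$ fall into $\lesssim C^{\omega(L)}$ orbits under $R^\times$. They have height $\lesssim1$ and are not isogenous to $x$. Summed over all $v$, each orbit therefore contributes
\[\lesssim\cN_{x,P}(R,1)\lesssim C^{\omega(L)}HL^{-1/6}\]
by \eqref{far}. This proves the lemma.
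\end{proof}

\end{document}
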